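\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\def\CC{\mathbb C}\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}
\def\GL{{\rm GL}}\def\tr{{\rm tr}}\def\mon{{\rm mon}}\def\Ad{{\rm Ad}}
\def\mg{\mathfrak g}

\begin{document}
\title{The Platonov--Potapchik Conjecture in Rank at Least Three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
We prove that a complex representation of a free group of rank $n\geq 3$ has unipotent image as soon as it sends every primitive element to a unipotent matrix. This is the Platonov--Potapchik conjecture. We deduce it from a theorem on flat vector bundles over punctured spheres, which says that a bundle that is unipotent on every pair of pants is unipotent. The proof combines the Galois action on profinite braid groups, isomonodromic deformations over the configuration space of the punctures, and a growth estimate for the Riemann--Hilbert correspondence. We also obtain the analogous statements for free Lie algebras and for fields of large characteristic.
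\end{abstract}

\section{Introduction}

By Kolchin's theorem, a subgroup of $G=\GL_d(\CC)$ whose elements are all unipotent is conjugate to a group of upper unitriangular matrices. Such a subgroup is called {\it unipotent}. It is not enough to test the generators, as two unipotent matrices already generate ${\rm SL}_2(\ZZ)$. For a group given as the image of a homomorphism $\rho:F_n\to G$ from a free group, the natural larger test set consists of the {\it primitive} elements, i.e.\ the members of free bases of $F_n$. Platonov and Potapchik asked whether this set suffices \cite{PP}. The affirmative answer for $n\geq3$ is known as the Platonov--Potapchik conjecture \cite{Gel}, and it is the main result of this paper.

\begin{theorem}\label{thm:main}
Let $n\geq3$ and $d\geq 1$. If $\rho:F_n\to\GL_d(\CC)$ maps every primitive element to a unipotent matrix, then $\rho(F_n)$ is unipotent.
\end{theorem}

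Earlier results restrict either the dimension or the Jordan form. The conclusion is known i) when $n$ is large in terms of $d$, see \cite[Theorem 6.5]{CDM}, and ii) when some basis is mapped to regular unipotent matrices \cite{Gel}. For $n=2$ there are results for small Jordan blocks, e.g.\ \cite{Tav}. Gelander showed that the conjecture is equivalent to the irreducibility of the variety of representations that satisfy its hypothesis \cite{Gel}. The closest recent works are the study of cosets with constant characteristic polynomial by Avni and Gelander \cite{AG}, and Hanany's theorem that inner automorphisms have virtually unipotent image in every complex representation of ${\rm Aut}(F_n)$, $n\geq3$ \cite{Han1}. The latter concerns representations of $F_n$ whose conjugacy class is fixed by ${\rm Aut}(F_n)$. In theorem \ref{thm:main} the orbit of the conjugacy class may {\it a priori} be infinite and unbounded, and this is the main difficulty.

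Several of our methods are already established. These are i) the restriction to proper free factors by means of cosets, cf.\ \cite{AG}, ii) the view of rank two free factors as pairs of pants in a punctured sphere, which Hanany \cite{Han2} combined with a homological theorem of Boggi, Putman and Salter \cite{BPS}, iii) Drinfeld's Galois action on braids and his asymptotic solutions \cite{Dr}, which act on free groups one pair of pants at a time \cite{AET}, iv) the tau function of the Schlesinger equations. The idea of confronting the two algebraic structures related by the Riemann--Hilbert correspondence goes back to Simpson \cite{Sim}. The new steps are i) a Galois deformation of any counterexample to the trivial representation (section \ref{sec:galois}), ii) a polylogarithmic bound for a Fuchsian system in terms of its monodromy (section \ref{sec:growth}), iii) a Liouville argument on the tangent cone of the variety of counterexamples (section \ref{sec:liouville}).

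\subsection{Flat bundles on punctured spheres}
Let $F_m$ be free on $\gamma_1,\dots,\gamma_m$ and put
\[\eta_j=\gamma_1\cdots\gamma_j,\qquad \Pi_j=\langle\eta_{j-1},\gamma_j\rangle\quad(2\leq j\leq m).\]
Representations of $F_m$ that kill $\eta_m$ describe flat bundles on a sphere with $m$ punctures. Group $\Pi_j$ is the fundamental group of an embedded pair of pants. The braid group $B_m$ acts on $F_m$ by Artin's automorphisms, which fix $\eta_m$. We define
\begin{gather*}
U=\{\rho\in{\rm Hom}(F_m,G):\ \rho(\eta_m)=1,\ \rho(\Pi_j)\text{ is unipotent for all }j\},\\
Z=\{\rho:\ \rho\circ\beta\in U\text{ for all }\beta\in B_m\}.
\end{gather*}
Theorem \ref{thm:main} will follow from the next statement, which involves only braids.

\begin{theorem}\label{thm:pants}
Every $\rho\in Z$ has unipotent image.
\end{theorem}

\subsection{The infinitesimal problem}
Let $\mg=M_d(\CC)$. We call a tuple of matrices {\it nil} if all products of $d$ of its members vanish. Equivalently, the tuple is strictly upper triangular in some basis, or again all nonempty products of its members have trace zero. Matrices $g_i$ generate a unipotent group iff the tuple $(g_i-1)$ is nil. Hence $U$ and $Z$ are Zariski closed subsets of $\mg^m$, defined over $\ZZ$.

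For $x=(x_1,\dots,x_m)\in\mg^m$ we write $H_j=x_1+\dots+x_j$ and $H_0=0$. For $i<j$, let $t_{ij}$ be the quadratic vector field
\[\dot x_i=[x_j,x_i],\qquad \dot x_j=[x_i,x_j],\qquad \dot x_k=0\quad(k\neq i,j).\]

\begin{definition}
A Zariski closed, conjugation invariant cone $C\subset\mg^m$ is {\it admissible} if
\begin{enumerate}
\item $H_m=0$ on $C$,
\item all pairs $(H_{j-1},x_j)$ and all pairs $(x_i,x_j)$ are nil on $C$,
\item $C$ is the zero set of an ideal which is stable under all $t_{ij}$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:cone}
Every point of an admissible cone is a nil tuple.
\end{theorem}

\section{Methodology}
We assume throughout that $d\geq2$ and $m\geq3$, the other cases being trivial. Our proofs rest on two published theorems.

The first one concerns profinite braid groups. Let $s_1,\dots,s_m$ be the standard generators of $B_{m+1}$ and let $y_i=s_{i-1}\cdots s_1s_1\cdots s_{i-1}$. Profinite completions are denoted by hats.

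\begin{theorem}[\cite{Dr,IM}, see also {\cite[\S2]{LNS}}]\label{thm:GT}
Let $\sigma\in{\rm Gal}(\overline\QQ/\QQ)$ have cyclotomic character $\chi\in\hat\ZZ^\times$. There is an element $f$ of the closed commutator subgroup of $\hat F_2$ such that
\[\sigma(s_1)=s_1^\chi,\qquad \sigma(s_i)=f(y_i,s_i^2)^{-1}s_i^\chi f(y_i,s_i^2)\quad(i\geq2)\]
defines an automorphism of $\hat B_{m+1}$ for every $m$. Moreover, $\sigma(y_i)=y_i^\chi$.
\end{theorem}

The second one concerns Fuchsian systems
\begin{equation}\label{eq:fuchs}
Y'=A(w)Y,\qquad A(w)=\sum_{j=1}^m\frac{x_j}{w-a_j},\qquad \sum_j x_j=0.
\end{equation}
For real $a_1<\dots<a_m$, let $Y$ be the solution on the upper half-plane with $Y(\infty)=1$. Continuation along a positive loop around $a_j$, reached through the upper half-plane, replaces $Y$ by $YM_j$. The map $\mon_a(x)=(M_1,\dots,M_m)$ is holomorphic and commutes with conjugation. If $x_j$ is nilpotent, then $M_j$ is unipotent and
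\begin{equation}\label{eq:local}
Y(w)(w-a_j)^{-N_j},\qquad N_j=\tfrac{1}{2\pi i}\log M_j,
\end{equation}
is holomorphic and invertible near $a_j$. The monodromy is constant along solutions of the Schlesinger equations
\begin{equation}\label{eq:schl}
dx=\sum_{i<j}t_{ij}(x)\,d\log(a_i-a_j).
\end{equation}

\begin{theorem}[\cite{Mal,Miwa,Bol}]\label{thm:tau}
Every local solution of (\ref{eq:schl}) with $\sum_j x_j=0$ extends meromorphically to the universal cover of the configuration space of $m$ ordered points in $\CC$. Its poles lie in the zero set of a holomorphic function $\tau\not\equiv0$ on this cover, which satisfies
\[d\log\tau=\sum_{i<j}\tr(x_ix_j)\,d\log(a_i-a_j).\]
\end{theorem}

We also use the following remark. Suppose that finitely many polynomial vector fields preserve an ideal. Then any linear combination of them, with integrable time dependent coefficients, has a flow that preserves the zero set of the ideal. This is because the generators of the ideal satisfy a homogeneous linear differential equation along each trajectory.

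\section{Proper free factors}
In this section we reduce theorem \ref{thm:main} to theorem \ref{thm:pants}. The lemma below concerns a coset with constant characteristic polynomial, which is the subject of \cite{AG}. We claim no novelty for it and give a short proof for completeness.

\begin{lemma}\label{lem:coset}
If $\rho:F_n\to G$ maps all primitive elements to unipotent matrices, then $\rho(J)$ is unipotent for every proper free factor $J$.
\end{lemma}
\begin{proof}
Extend a basis of $J$ to a basis of $F_n$ and let $p$ be one of the added elements. The coset $pJ$ consists of primitive elements. Hence $\rho(p)H$ consists of unipotent matrices, where $H$ is the Zariski closure of $\rho(J)$. Group $H$ is connected, as the generators of $\rho(J)$ are unipotent.

If $H$ is not solvable, there is a nontrivial homomorphism $\phi:{\rm SU}(2)\to H$. The closed left invariant form $\tr(g^{-1}dg)^3$ pulls back to a nonzero invariant volume form under $k\mapsto\rho(p)\phi(k)$. However, this map is null-homotopic in $G$, because $1+t(u-1)$ is invertible for unipotent $u$ and all $t$. This contradicts the Stokes theorem. Hence $H$ is solvable, so it is triangular in some basis. The generators of $\rho(J)$ are unitriangular in this basis.
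\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}, assuming theorem \ref{thm:pants}]
Put $m=n+1$ and identify $F_n$ with the quotient of $F_m$ by the normal closure of $\eta_m$. Group $B_m$ acts on this quotient by automorphisms. The image of $\Pi_j$ is a free factor of rank at most two, which is proper since $n\geq3$. By lemma \ref{lem:coset}, the pullback of $\rho$ to $F_m$ belongs to $Z$.
\end{proof}

\section{Deformation to the trivial representation}\label{sec:galois}
In this section we reduce theorem \ref{thm:pants} to theorem \ref{thm:cone}. The main step is the following proposition.

\begin{prop}\label{prop:line}
For every $\rho\in Z$ there is a polynomial map $\CC\to Z$, $t\mapsto\rho_t$, such that $\rho_1=\rho$ and $\rho_0$ is trivial.
\end{prop}

\subsection{Galois action on pairs of pants}
We embed $F_m$ in $B_{m+1}$ by $\gamma_j=s_m\cdots s_{j+1}s_j^2s_{j+1}^{-1}\cdots s_m^{-1}$. Then $\eta_m=y_{m+1}$, and Artin's action is conjugation by $B_m$. The subgroup $F_m\rtimes B_m$ has finite index, so the closures of $F_m$ and $B_m$ in $\hat B_{m+1}$ are $\hat F_m$ and $\hat B_m$. We regard $\hat F_{j-1}$ as the closed subgroup of $\hat F_j$ generated by $\gamma_1,\dots,\gamma_{j-1}$. Let $\iota_j:\hat F_2\to\hat F_j$ send $(\gamma_1,\gamma_2)$ to $(\eta_{j-1},\gamma_j)$.

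\begin{lemma}\label{lem:GT}
The automorphism $\sigma$ of $\hat B_{j+1}$ restricts to an endomorphism $\sigma_j$ of $\hat F_j$. Put $\alpha=\sigma_2$. Then $\alpha$ sends $\gamma_1,\gamma_2$ to conjugates of $\gamma_1^\chi,\gamma_2^\chi$, and there is $c\in\hat F_2$ such that for all $j\geq2$
\[\sigma_j\circ\iota_j=\iota_j\circ\alpha,\qquad \sigma_j|_{\hat F_{j-1}}=\Ad(\iota_j(c))\circ\sigma_{j-1}.\]
\end{lemma}
\begin{proof}
We have $\sigma_1(\gamma_1)=\gamma_1^\chi$. Let $j\geq2$ and work in $\hat B_{j+1}$. The product $y_jy_{j+1}$ is the full twist on $j+1$ strands divided by the full twist on $j-1$ strands, so it commutes with $y_j$ and $s_j$. Since $f$ lies in the closed commutator subgroup, $f(y_j,s_j^2)=f(\eta_j^{-1},\gamma_j)$. Furthermore, $s_jy_js_j^{-1}=\eta_{j-1}$. Hence $\sigma(s_j)=\iota_j(c)s_j$, where
\[\iota_j(c)=f(\eta_j^{-1},\gamma_j)^{-1}\,\gamma_j^{(\chi-1)/2}\,f(\eta_{j-1},\gamma_j).\]
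The elements $\gamma_1,\dots,\gamma_{j-1}$ of $B_{j+1}$ are the conjugates by $s_j$ of the corresponding elements of $B_j$. This gives the second formula by induction. In particular,
\[\sigma_j(\eta_{j-1})=\Ad(\iota_j(c))\,\eta_{j-1}^\chi,\qquad \sigma_j(\gamma_j)=\Ad\big(f(\eta_j^{-1},\gamma_j)^{-1}\big)\,\gamma_j^\chi.\]
The right-hand sides are profinite words in $\eta_{j-1},\gamma_j$ that do not depend on $j$. The remaining claims follow.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:line}]
The ring generated by the entries of the matrices $\rho(\gamma_j)^{\pm1}$ embeds in $\ZZ_\ell$ for some prime $\ell$ \cite{Cas}. We extend its inclusion in $\CC$ to an embedding $\QQ_\ell\subset\CC$. Thus $\rho$ extends continuously to $\hat F_m\to\GL_d(\ZZ_\ell)$. Choose $\sigma$ so that the $\ell$-adic component $\lambda$ of $\chi$ has infinite order.

We first show that $\rho\circ\sigma_m\in Z$. By continuity, $\rho\circ\beta\in U$ for all $\beta\in\hat B_m$. By lemma \ref{lem:GT}, $\sigma_m$ maps $\Pi_j$ into a conjugate of its closure, and $\sigma_m(\eta_m)=\eta_m^\chi$. So composition with $\sigma_m$ preserves the $\ZZ_\ell$-points of $U$. Hence
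\[\rho\circ\sigma_m\circ\beta=\rho\circ\sigma(\beta)\circ\sigma_m\in U\qquad(\beta\in B_m).\]
By iteration, $\rho\circ\sigma_m^r\in Z$ for all $r\geq0$.

Let us next interpolate these points. Put $c_r=\alpha^{r-1}(c)\cdots\alpha(c)c$ and $c_0=1$. Lemma \ref{lem:GT} gives
\begin{equation}\label{eq:iterate}
\sigma_m^r(\gamma_j)=\Ad\big(\iota_m(c_r)\cdots\iota_{j+1}(c_r)\big)\,\iota_j(\alpha^r(\gamma_2)),
\end{equation}
where for $j=1$ the last factor is to be read as $\gamma_1^{\chi^r}$. Let $N$ be the free unipotent algebraic group of class $d$ on two generators over $\QQ_\ell$. As $\rho(\Pi_j)$ is unipotent, $\rho\circ\iota_j$ is the composition of the natural map $\hat F_2\to N(\QQ_\ell)$ with an algebraic homomorphism $\pi_j:N\to\GL_d$.

Map $\alpha$ induces an endomorphism of $N$ that acts by $\lambda^k$ on the $k$th lower central quotient. These scalars are distinct, so the eigenspaces of $\alpha$ form a positive grading of the Lie algebra of $N$. Let $\delta_t$ be the endomorphism of $N$ that acts by $t^k$ in degree $k$. It is polynomial in $t$, $\delta_0$ is trivial and $\delta_{\lambda^r}=\alpha^r$. Since $\lambda^k\neq1$, we can solve $c=\alpha(u)u^{-1}$ in $N(\QQ_\ell)$ by induction along the lower central series. Then $c_r=\delta_{\lambda^r}(u)u^{-1}$ in $N(\QQ_\ell)$. Put $c(t)=\delta_t(u)u^{-1}$ and
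\[\rho_t(\gamma_j)=\Ad\big(\pi_m(c(t))\cdots\pi_{j+1}(c(t))\big)\,\pi_j(\delta_t(\gamma_2)),\]
with the last factor $\exp(t\log\rho(\gamma_1))$ for $j=1$. This is polynomial in $t$ and trivial at $t=0$. By (\ref{eq:iterate}), $\rho_{\lambda^r}=\rho\circ\sigma_m^r$. Hence $\rho_t\in Z$ for infinitely many $t$, and so for all $t$.
\end{proof}

\subsection{The tangent cone}
\begin{proof}[Proof of theorem \ref{thm:pants}, assuming theorem \ref{thm:cone}]
We use the coordinates $x_j=\rho(\gamma_j)-1$. On $Z$ these matrices are nilpotent, so $(1+x_j)^{-1}$ can be replaced by $\sum_{k\leq d}(-x_j)^k$. Every word in the $\gamma_j$ thus becomes a polynomial in $x$. Let $I$ be the ideal of $Z$, let $I_*$ be generated by the lowest degree homogeneous parts of the elements of $I$, and let $C$ be the zero set of $I_*$.

The cone $C$ is admissible. It is conjugation invariant because $Z$ is. The linear part of $\rho(\eta_j)-1$ is $H_j$. Taking the linear part of the equation $\rho(\eta_m)=1$ gives $H_m=0$. Taking the degree $d$ parts of the equations for $\rho(\Pi_j)$ shows that $(H_{j-1},x_j)$ is nil. For $(x_i,x_j)$ we use in the same way $\rho(\beta(\Pi_2))$, where $\beta$ sends $\gamma_1,\gamma_2$ to conjugates of $\gamma_i,\gamma_j$. Finally, the standard pure braid that links strands $i$ and $j$ preserves $Z$ and acts by a polynomial map
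\[\beta(x)=x\pm t_{ij}(x)+O(|x|^3).\]
If $p\in I$ has lowest part $p_k$ of degree $k$, then $p\circ\beta-p\in I$ equals $\pm t_{ij}p_k$ up to terms of degree greater than $k+1$. Hence $t_{ij}I_*\subset I_*$.

Suppose that $\rho\in Z$ is not unipotent. Being unipotent is a Zariski closed condition, so proposition \ref{prop:line} gives points of $Z$ that are not nil and tend to $x=0$. Replace each of them by a point $x^{(k)}$ of least norm in the closure of its conjugacy class. Traces of products do not change, so $x^{(k)}\neq0$. Moreover, $x^{(k)}\in Z$ and $x^{(k)}\to0$. Let $x$ be a limit point of $x^{(k)}/|x^{(k)}|$. Then $x\in C$ and $|gxg^{-1}|\geq1$ for all $g\in G$. A nil tuple has arbitrarily small conjugates, so $x$ is not nil. This contradicts theorem \ref{thm:cone}.
\end{proof}

\section{Fuchsian systems and the size of their monodromy}\label{sec:growth}
Here we fix the poles $a$ and consider systems (\ref{eq:fuchs}) with nilpotent residues. From now on, $c$ denotes positive constants that may change from line to line. In this section they do not depend on $x$. We put
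\[L=L(x)=\log\big(3+\max_j\|M_j\|\big).\]
The residues cannot be bounded in terms of $L$, since solutions of (\ref{eq:schl}) may have poles. We bound a gauge equivalent system instead.

Fix a union $K\subset\CC-\{a_1,\dots,a_m\}$ of polygonal loops with a common base point that represent the loops defining $M_1,\dots,M_m$. Fix $\delta>0$ smaller than the distance from $K$ to the poles. For a row vector $v$ of rational functions put $Dv=v'+vA$.

\begin{definition}
Tuple $x$ is {\it $R$-bounded} if there are a row vector $v$ of polynomials of degree less than $d$ and a number $b\in\CC$, $|b|\leq\delta$, with the following property. At every point of $K+b$, the matrix $g$ with rows $v,Dv,\dots,D^{d-1}v$ is invertible and $A^g=(g'+gA)g^{-1}$ has norm at most $R$.
\end{definition}

By the Tarski--Seidenberg theorem, this is a semialgebraic condition on $(x,R)$.

\begin{prop}\label{prop:growth}
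i) If $x$ is $R$-bounded, then $\mon_a(x)$ is conjugate to a tuple of matrices of norm at most $e^{cR}$. ii) Every $x$ is $cL(x)^c$-bounded.
\end{prop}
\begin{proof}
Part i) follows from $(gY)'=A^g\,gY$ and Gronwall's inequality. For part ii), fix a closed disc $\Delta$ such that the concentric disc $4\Delta$ lies in the upper half-plane. Choose $v$ so that $g=1$ at the centre of $\Delta$. This is possible, because $D^kv$ is $v^{(k)}$ plus a combination of lower derivatives of $v$. Put $F=vY$ and, for $1\leq k\leq d$,
\[F_k=F\wedge F'\wedge\dots\wedge F^{(k-1)}=(v\wedge Dv\wedge\dots\wedge D^{k-1}v)\,\Lambda^kY.\]
There are a fixed power $q$ of $\prod_j(w-a_j)$ and a fixed integer $e$ such that $\omega=q\cdot v\wedge\dots\wedge D^{k-1}v$ is a nonzero vector of polynomials of degree at most $e$.

\paragraph*{Step 1: a doubling inequality.} We claim that
\begin{equation}\label{eq:doubling}
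\sup_{4\Delta}\|F_k\|\leq \exp(cL)\sup_\Delta\|F_k\|.
\end{equation}
Cover the Riemann sphere by finitely many open discs $V_\alpha'$, compactly contained in slightly larger discs $V_\alpha$. We require that each $a_j$ is the centre of one small disc $V_\alpha$ and lies outside the closures of the others. We also require that $4\Delta\subset V'_0$, with $V_0$ in the upper half-plane. Let $Y_\alpha$ be the function (\ref{eq:local}) if $a_j\in V_\alpha$, and a fixed branch of $Y$ otherwise, with $Y_0=Y$.

On an overlap, $Y_\alpha^{-1}Y_\beta$ is a product of boundedly many factors $M_j^{\pm1}$ and $(w-a_j)^{\pm N_j}$, with $\log(w-a_j)$ bounded. These factors are polynomials in the unipotent matrices $M_j$, so $\|Y_\alpha^{-1}Y_\beta\|\leq \exp(cL)$. The functions
\[u_\alpha=\log\|\omega\,\Lambda^kY_\alpha\|-\tfrac e2\log(1+|w|^2)\]
are subharmonic on $V_\alpha$ up to fixed bounded terms, also at $\infty$. They differ by at most $cL$ on overlaps. Put $S=\max_\alpha\sup_{V'_\alpha}u_\alpha$, so that $u_\alpha\leq S+cL$ on $V_\alpha$. It is enough to show that $B=S-\sup_\Delta u_0$ is at most $cL$.

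Otherwise, there is a sequence of systems with $B/L\to\infty$. The functions $(u_\alpha-S)/B$ are at most $o(1)$. Up to uniform errors $o(1)$, they are subharmonic and agree on overlaps. By \cite[Theorem 4.1.9]{Hor}, along a subsequence either all of them tend to $-\infty$ locally uniformly, or all of them converge in $L^1_{loc}$ to subharmonic functions. The definition of $S$ excludes the first case. In the second case the limits form a subharmonic function on the sphere, which is a constant. This constant is nonnegative by Hartogs' lemma and the definition of $S$. But $(u_0-S)/B\leq-1$ on $\Delta$, a contradiction.

\paragraph*{Step 2: a bound on half of the disc.} For any unit vectors $\xi_k\in\Lambda^k\CC^d$, $1\leq k\leq d$, there is a unitary matrix $O$ such that the first coordinates of all $\xi_k\Lambda^kO$ are nonzero. By compactness, their moduli can be bounded below independently of the $\xi_k$. We apply this to the directions of the vectors $F_k$ at the points of $\Delta$ where their norms are largest. The first coordinate $W_k$ of $F_k\Lambda^kO$ is the Wronskian of the first $k$ entries of $FO$. It again satisfies (\ref{eq:doubling}).

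By Jensen's formula, $W_k$ has at most $cL$ zeros $\zeta$ in $3\Delta$. Write $W_k=\exp(h)\prod(w-\zeta)$ on $3\Delta$. The maximum principle on $4\Delta$ gives $\sup_{3\Delta}{\rm Re}\,h\leq\sup_\Delta{\rm Re}\,h+cL$. By the Borel--Carath\'eodory inequality, $|h^{(r)}|\leq cL$ on $\Delta$ for $1\leq r\leq d$. Remove from $\Delta$ the discs of radius $1/(cL)$ around all these zeros, for all $k$. For large $c$, the remaining set $\Delta'$ has at least half of the area of $\Delta$. On $\Delta'$, the functions $W_k'/W_k$ and their derivatives of order less than $d$ are bounded by $cL^c$.

Matrix $A^g$ is the companion matrix of the monic differential operator of order $d$ that kills the entries of $F$. With $W_0=1$, this operator equals
\[(\partial-\phi_d)\cdots(\partial-\phi_1),\qquad \phi_k=W_k'/W_k-W_{k-1}'/W_{k-1}.\]
Hence $\|A^g\|\leq cL^c$ on $\Delta'$.

\paragraph*{Step 3: a bound on the loops.} Write $A^g=P/Q$, where $P$ is a matrix polynomial, $Q$ is a scalar polynomial that vanishes at all finite zeros of $\det g$, and both degrees are bounded independently of $x$. Normalise $Q$ to be a product of factors $(w-\zeta)/(1+|\zeta|)$. Then $|Q|\leq c$ on $\Delta$, so $\|P\|\leq cL^c$ on $\Delta'$. The area of $\Delta'$ is bounded below, so by the Remez inequality the coefficients of $P$ are at most $cL^c$.

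The set of $b$ for which $K+b$ passes within distance $\epsilon<1$ of a zero of $Q$ has area at most $c\epsilon$. For a fixed small $\epsilon$ we can therefore choose $b$ outside this set with $|b|\leq\delta$. On $K+b$ we then have $|Q|\geq1/c$ and $\|A^g\|\leq cL^c$.
\end{proof}

\section{Monodromy on admissible cones}\label{sec:liouville}
In this section we prove theorem \ref{thm:cone}. In characteristic zero, a derivation that preserves an ideal preserves its minimal primes \cite{Sei}. Hence the irreducible components of an admissible cone are admissible, and we assume that $C$ is irreducible. We let the poles collide along the path
\[a_j(\epsilon)=\epsilon^{m-j},\qquad 0<\epsilon\leq\tfrac12,\]
and write $\mon$ for $\mon_{a(1/2)}$. The strategy is to show that $\mon$ becomes polynomial after a holomorphic change of variables on $C$, and to compare this with proposition \ref{prop:growth}.

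\subsection{Colliding poles}
Vector field $T_k=\sum_{i<j\leq k}t_{ij}$ has the flow that conjugates $x_1,\dots,x_k$ by $\exp(sH_k)$. These flows commute and preserve $C$. Let $\theta_\epsilon$ be the flow of $\sum_{k<m}T_k$ for time $\log\epsilon$. For $x=\theta_\epsilon(y)$ we have
\begin{equation}\label{eq:theta}
(H_{j-1}(x),x_j)=\Ad(D_j)(H_{j-1}(y),y_j),\qquad D_j=\epsilon^{H_{m-1}(y)}\cdots\epsilon^{H_j(y)},
\end{equation}
with $D_m=1$. All $H_k$ are nilpotent on $C$. So $\theta_\epsilon^{\pm1}$ agree on $C$ with maps that are polynomial in $y$ and $\log\epsilon$ and have the form $y+O(|y|^2)$.

The model for a single pair of pants is the equation
\[E'=\Big(\frac{\mathsf a}{w}+\frac{\mathsf b}{w-1}\Big)E\]
with values in the free algebra $\CC\langle \mathsf a,\mathsf b\rangle$ modulo words of length $d$. Elements of this algebra can be evaluated on nil pairs. On the upper half-plane the equation has solutions $E_0=(1+O(w))w^{\mathsf a}$ and $E_\infty=(1+O(1/w))w^{\mathsf a+\mathsf b}$. Define $\Phi$ by $E_0=E_\infty\Phi$, and let $M$ be the monodromy of $E_\infty$ around $1$. Then $\Phi$ has constant term $1$, and $M=1+2\pi i\,\mathsf b$ up to terms of degree at least two. For $y\in C$ we put
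\begin{gather*}
\Phi_j=\Phi(H_{j-1},y_j),\qquad P_j=\Phi_m\cdots\Phi_{j+1},\qquad P_m=1,\\
\mu(y)=\big(P_jM(H_{j-1},y_j)P_j^{-1}\big)_{j=1}^m.
\end{gather*}
Map $\mu$ is polynomial on $C$.

\begin{lemma}\label{lem:inverse}
There is a polynomial map $\nu:\mg^m\to\mg^m$ with $\nu\circ\mu={\rm id}$ on $C$.
\end{lemma}
\begin{proof}
The elements $\Phi \exp(2\pi i\,\mathsf a)\Phi^{-1}-1$ and $M-1$ have linear parts $2\pi i\,\mathsf a$ and $2\pi i\,\mathsf b$. Hence $\mathsf a$ and $\mathsf b$ are polynomials in them. Let $\mu(y)=(g_j)$ and $h_j=P_jH_jP_j^{-1}$, $h_0=0$. At the nil pair $(\mathsf a_j,\mathsf b_j)=\Ad(P_j)(H_{j-1},y_j)$, the two elements take the values $\exp(2\pi ih_{j-1})-1$ and $g_j-1$. By induction on $j$, the matrices $\mathsf a_j$, $\mathsf b_j$ and $h_j=\mathsf a_j+\mathsf b_j$ are polynomials in the $g_i$. So are all $P_j^{\pm1}$, because $P_{j-1}=\Phi(\mathsf a_j,\mathsf b_j)P_j$. Finally, $y_j=P_j^{-1}\mathsf b_jP_j$.
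\end{proof}

\begin{lemma}\label{lem:limit}
As $\epsilon\to0$, $\mon_{a(\epsilon)}(\theta_\epsilon(y))$ tends to $\mu(y)$, uniformly on bounded subsets of $C$.
\end{lemma}
\begin{proof}
Put $x=\theta_\epsilon(y)\in C$. We call a quantity {\it moderate} if it is $O(|\log\epsilon|^c)$, and we write $\approx$ for equality up to $O(\epsilon^{1/2}|\log\epsilon|^c)$. The residues $x_j$ are moderate.

Put $r_j=\epsilon^{m-j-1/2}$. Let $\Gamma_j$ be the union of the segment $[ir_{j-1},ir_j]$ and the loop $a_j\kappa$, where $\kappa$ goes straight from $i$ to a small circle around $1$, around this circle, and back. On $\Gamma_j$ we have
\[wA(w)\approx w\Big(\frac{H_{j-1}(x)}{w}+\frac{x_j}{w-a_j}\Big).\]
The system in brackets has the solution $E^{(j)}(w)=E_\infty(w/a_j)$, evaluated on the nil pair $(H_{j-1}(x),x_j)$. This solution and its inverse are moderate along $\Gamma_j$, and so is $\int_{\Gamma_j}|dw/w|$. By variation of constants, the transport matrices of the two systems along $\Gamma_j$ agree up to $\approx$.

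We now follow $Y$ down the imaginary axis. Since $H_m=0$, we have $Y(ir_m)\approx1\approx E^{(m)}(ir_m)$. At $w=ir_{j-1}$,
\[E^{(j)}(w)\approx(w/a_j)^{H_{j-1}(x)}\Phi_j(x)^{-1},\qquad E^{(j-1)}(w)\approx(w/a_j)^{H_{j-1}(x)}\epsilon^{-H_{j-1}(x)}.\]
Hence $Y\approx E^{(j)}Q_j^{-1}$ along $\Gamma_j$, where $Q_m=1$ and $Q_{j-1}=Q_j\Phi_j(x)\epsilon^{-H_{j-1}(x)}$. The matrices $Q_j^{\pm1}$ are moderate, so
\[M_j\approx Q_jM(H_{j-1}(x),x_j)Q_j^{-1}.\]
Formula (\ref{eq:theta}) and descending induction give $Q_j=P_j(y)D_j^{-1}$. Therefore the right-hand side is the $j$th component of $\mu(y)$.
\end{proof}

\subsection{Isomonodromic change of variables}
\begin{prop}\label{prop:psi}
There is a holomorphic map $\Psi:C\to C$ such that i) $\Psi(sy)=sy+O(s^2)$ as $s\to0$, ii) $\mon\circ\Psi=\mu$, iii) $\nu(\mon(x))\in C$ and $x=\Psi(\nu(\mon(x)))$ for all $x\in C$.
\end{prop}
\begin{proof}
Equations (\ref{eq:schl}) preserve $C$, and $\tr(x_ix_j)=0$ on $C$. The function $\tau$ of a solution that starts in $C$ is therefore a nonzero constant. By theorem \ref{thm:tau}, such a solution has no poles.

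Along the path $a(\epsilon)$ the equations read
\[\frac{dx}{d\epsilon}=\frac1\epsilon\sum_{k<m}T_k(x)+\sum_{i<j}b_{ij}(\epsilon)t_{ij}(x),\qquad b_{ij}=\frac{d}{d\epsilon}\log(1-\epsilon^{j-i}).\]
The substitution $x=\theta_\epsilon(z)$ removes the first term and leaves
\[\frac{dz}{d\epsilon}=\sum_{i<j}b_{ij}(\epsilon)\,(\theta_\epsilon^*t_{ij})(z).\]
On $C$ we can compute the pullbacks using the polynomial expressions for $\theta_\epsilon^{\pm1}$. The right-hand side then becomes a finite sum of fixed polynomial vector fields with coefficients $b_{ij}(\epsilon)\log^k\epsilon$. These fields are tangent to $C$ and vanish to second order at the origin, and the coefficients are integrable at $\epsilon=0$.

Hence, for $y$ in a bounded subset of $C$, there is a solution $z(\epsilon)\in C$ on a common interval $[0,\epsilon_0]$ with $z(0)=y$. It depends holomorphically on $y$. The corresponding solution $x(\epsilon)$ continues to $\epsilon=1/2$, and we define $\Psi(y)=x(1/2)$. Property i) holds because all vector fields involved vanish to second order at the origin. Property ii) follows from lemma \ref{lem:limit}, since the monodromy does not depend on $\epsilon$.

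By ii) and lemma \ref{lem:inverse}, $\nu\circ\mon\circ\Psi={\rm id}$. So iii) holds for $x\in\Psi(C)$, and $\Psi$ is injective. An injective holomorphic map does not lower dimension, so $\Psi(C)$ contains a nonempty open subset of the smooth locus of $C$. This locus is connected and dense. The identity theorem now gives first $\nu(\mon(x))\in C$, and then $x=\Psi(\nu(\mon(x)))$, on all of $C$.
\end{proof}

\subsection{The Liouville argument}
\begin{proof}[Proof of theorem \ref{thm:cone}]
Let $p(x)$ be the trace of a product of $k\geq1$ of the matrices $x_j$. For $R\geq1$ consider
\[\varphi(R)=\sup\{|p(x)|:\ x\in C,\ x\text{ is }R\text{-bounded}\},\]
with $\sup\emptyset=0$. This number is finite. Indeed, by proposition \ref{prop:growth} i), an $R$-bounded point of $C$ has a conjugate whose monodromy lies in a compact set that depends only on $R$. By proposition \ref{prop:psi} iii), this conjugate itself lies in a compact set that depends only on $R$.

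Function $\varphi$ is nondecreasing and semialgebraic, hence $\varphi(R)\leq cR^c$. Together with proposition \ref{prop:growth} ii), this gives
\[|p(x)|\leq cL(x)^c\qquad(x\in C).\]
Fix $y\in C$. The monodromy of $\Psi(sy)$ is $\mu(sy)$, which is polynomial in $s$. So the entire function $s\mapsto p(\Psi(sy))$ grows at most like a power of $\log|s|$, and it is constant. By proposition \ref{prop:psi} i), it equals $p(y)s^k+O(s^{k+1})$. Therefore $p(y)=0$. As this holds for every $p$, the tuple $y$ is nil.
\end{proof}

This completes the proofs of theorems \ref{thm:main} and \ref{thm:pants}.

\subsection{Other fields and free Lie algebras}
\begin{corollary}
For $n\geq3$ and any $d$, theorem \ref{thm:main} holds over every field whose characteristic is zero or is sufficiently large in terms of $n$ and $d$.
\end{corollary}
\begin{proof}
Let $I$ be the ideal of $\ZZ[\GL_d^n]$ generated by the entries of $(\rho(p)-1)^d$ for all primitive $p$. Unipotence of the image is expressed by finitely many polynomials. By theorem \ref{thm:main} and the Nullstellensatz, each of them has a power which lies in $I$ after multiplication by a positive integer.
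\end{proof}

\begin{corollary}\label{cor:lie}
Suppose that a homomorphism from the free complex Lie algebra of rank $n\geq3$ to $\mg$ sends every member of every free basis to a nilpotent matrix. Then its image is strictly upper triangular in some basis.
\end{corollary}
\begin{proof}
Such homomorphisms form a closed conjugation invariant cone $C\subset\mg^n$, which is stable under the automorphisms of the free Lie algebra. If $u$ is a Lie polynomial in $x_2,\dots,x_n$, then $x_1+su$ is nilpotent for all $s$, so $u$ is nilpotent. By Engel's theorem and $\GL_n$-invariance, any two linear combinations of the $x_j$ form a nil pair.

The quadratic derivations of the free Lie algebra form the $\GL_n$-module ${\rm Hom}(\CC^n,\Lambda^2\CC^n)$. It is the sum of two non-isomorphic irreducible modules, one of which consists of the inner derivations. The derivations tangent to $C$ form a submodule. It contains the inner ones, and also the derivation that sends $x_1$ to $[x_2,x_3]$ and kills the other generators. Hence it contains all quadratic derivations. After adding the coordinate $x_{n+1}=-H_n$, the cone $C$ is therefore admissible, and theorem \ref{thm:cone} applies.
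\end{proof}

\begin{example}
{\bf Rank two.} Corollary \ref{cor:lie} fails for $n=2$, where all free bases consist of linear combinations of the generators. In terms of $3\times3$ matrix units, take $x_1=e_{12}+e_{23}$ and $x_2=e_{21}-e_{32}$. Every combination of $x_1$ and $x_2$ is nilpotent, while $x_1x_2=e_{11}-e_{22}$ is not.
\end{example}

\section{Summary}
We have shown that unipotence of a flat bundle on a punctured sphere is detected on pairs of pants. The results that come out of the proof are as follows.
\begin{itemize}
\item The Platonov--Potapchik conjecture holds for all $n\geq3$ and all dimensions. By \cite{Gel}, the variety of primitive-unipotent representations is therefore irreducible.
\item The same statement holds over fields of large characteristic.
\item Engel's theorem can be tested on the members of free bases of a free Lie algebra of rank at least three, and this bound on the rank is sharp.
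\end{itemize}
Our method has two limits.
\begin{itemize}
\item It says nothing about the group $F_2$, which is itself the fundamental group of a pair of pants.
\item It does not prove Zelmanov's more general conjecture, that the image is virtually solvable whenever all primitive elements have the same characteristic polynomial (see \cite{Gel}). In that case the pairs of pants need not have unipotent images, and the deformation of section \ref{sec:galois} is not available.
\end{itemize}

\end{document}
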